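\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}{Definition}[section]
\newtheorem{Lemma}{Lemma}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\fin}{\quad$\blacksquare$\medskip}

\title{Periodic Vibrations of Relativistic Membranes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In this paper we study timelike minimal hypersurfaces in Minkowski space which span a fixed round sphere, and prove that in every dimension $n\geqslant2$ there are infinitely many families of them that are smooth and periodic in time. For the circular drum in $\mathbb{R}^{1,3}$, every axisymmetric normal mode gives rise to such a family, whose frequencies have density one just below the linear frequency. No external parameter is introduced and no arithmetic property of the Bessel zeros is assumed. We also show that, with a clamped boundary, every periodic solution of the hyperbolic mean curvature flow is static.
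\end{abstract}

\section{Introduction}

The linear theory describes the motion of a drum as a superposition of normal modes, each of which is periodic in time. A membrane driven by its own mean curvature obeys this theory only to first order in the amplitude. Its relativistic law of motion says that the hypersurface swept out in Minkowski space has zero mean curvature. For the graph of a function $u(t,x)$, $x\in\mathbb{R}^n$, this is the quasilinear wave equation
\begin{equation}\label{mem}
\partial_t\Big(\frac{u_t}{\sqrt{1+|\nabla u|^2-u_t^2}}\Big)
=\operatorname{div}\Big(\frac{\nabla u}{\sqrt{1+|\nabla u|^2-u_t^2}}\Big).
\end{equation}

The long-time behavior of vibrating membranes is among the problems put forward by Yau \cite[p.~242]{Y}. On the whole space, small solutions of (\ref{mem}) exist globally because they disperse (Brendle \cite{Br}, Lindblad \cite{Li}). Closed plane strings and closed axisymmetric membranes become singular (Nguyen and Tian \cite{NT}, Wong \cite{Wo}). On a drum the waves cannot disperse, and nonlinear effects accumulate. For many quasilinear strings with fixed ends they destroy all small solutions \cite{KM}.

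This leads to the following question: does the exact equation (\ref{mem}), with a clamped boundary, still have infinitely many periodic motions? For $n=1$ the equation can be integrated, and periodic solutions are known (see \cite{KZ}, \cite{MPP}). For $n\geqslant2$ we know of no earlier construction of a nonstatic smooth solution on a ball which lasts for all time. We answer the question affirmatively for the ball in every dimension $n\geqslant2$ (Theorem \ref{main}). In the physical case $n=2$, and for odd $n\geqslant5$, every radial mode persists. In the other dimensions we prove this for all but finitely many radial modes. Nonradial modes and stability are not treated.

This is a small divisor problem. For semilinear wave equations there is a large theory, for example Craig and Wayne \cite{CW}, Berti and Bolle \cite{BB} and, for forced vibrations of a disc, Dong \cite{Do}. Among quasilinear results we mention Baldi \cite{Ba} on the forced Kirchhoff equation, whose wave speed is constant in space, and Temple and Young \cite{TY} on one-dimensional gas dynamics. The closest work is that of Xue \cite{X}. It constructs quasi-periodic solutions of finite regularity for quasilinear Klein--Gordon equations on an interval, including (\ref{mem}) with $n=1$ and an added mass term. There the mass is chosen so that the linear frequencies are Diophantine. Our equation has no such parameter, and its linear frequencies are zeros of Bessel functions. For $n=3$ they are completely resonant, and for $n=2$ we cannot exclude that one is an integer multiple of another. We show instead, by two exact identities, that the nonlinear frequency shifts remove every resonance that might occur.

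Several tools are taken from earlier work. Coupling a geometric equation to an equation for a diffeomorphism is the device of DeTurck \cite{D}; see \cite{HKL} for a hyperbolic form. Changes of variables which make the principal part constant were used by Plotnikov and Toland \cite{PT} and, for wave operators, by Chatzikaleas and Smulevici \cite{CS}. Such a change of variables is one of the unknowns in \cite{X}, where the frequency shift is also compared with the shift of the wave speed. The estimate of products of two small divisors follows \cite{BB}, and the use of an approximate inverse follows Zehnder \cite{Z}.

Section 2 sets up the gauge and states the existence theorem. In Section 3 we prove that the radial modes are nondegenerate, and in Section 4 we build approximate solutions from them. The linearized equations are solved in Section 5, and the theorem is proved in Section 6. Section 7 contrasts the result with the hyperbolic mean curvature flow.

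\section{The membrane equation in isothermal gauge}

Let $B$ be the unit ball of $\mathbb{R}^n$, $n\geqslant2$. On radial functions $\Delta=\partial_r^2+\frac{n-1}{r}\partial_r$. Let
$$\phi(r)=\Gamma(n/2)\,(2/r)^{n/2-1}J_{n/2-1}(r),$$
so that $\Delta\phi=-\phi$ and $\phi(0)=1$. Denote its positive zeros by $j_1<j_2<\cdots$. We fix $m$, put $R=j_m$, and look for a solution
\begin{equation}\label{ansatz}
u(t,x)=R^{-1}\sqrt\delta\;U(R\omega t,R|x|)
\end{equation}
with $\delta>0$ small and $\omega$ near $1$. Here $U(\tau,r)$ is defined on $\Sigma=(\mathbb{R}/2\pi\mathbb{Z})\times[-R,R]$. Equation (\ref{mem}) becomes
$$E:=r^{1-n}\partial_r\Big(\frac{r^{n-1}U_r}{S}\Big)-\omega^2\partial_\tau\Big(\frac{U_\tau}{S}\Big)=0,
\qquad S=\sqrt{1+\delta(U_r^2-\omega^2U_\tau^2)}.$$

Let $\mathcal Y$ be the space of smooth functions on $\Sigma$ which are even in $\tau$, even in $r$, and change sign under $\tau\mapsto\tau+\pi$. Their Fourier series contain only $\cos l\tau$ with $l$ odd. Let $\mathcal Y_0$ be the subspace vanishing at $r=\pm R$. We write $|\cdot|_s$ for the $C^s(\Sigma)$ norm, and
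$$\langle f,g\rangle=\int_0^{2\pi}\!\!\int_0^Rfg\,r^{n-1}dr\,d\tau,\qquad \|f\|^2=\langle f,f\rangle.$$
Even functions of $r$ are identified with radial functions on the ball of radius $R$. The two $C^s$ norms are equivalent by Taylor's formula. We use freely the interpolation inequalities and the tame estimates for products, compositions and inverse diffeomorphisms \cite[Part II]{Ha}.

The derivative of $E$ with respect to $U$ is $Lh=r^{1-n}\partial_i(r^{n-1}a^{ij}\partial_jh)$, where
$$a(\xi,\xi)=\frac{\xi_r^2-\omega^2\xi_\tau^2}{S}-\frac{\delta(U_r\xi_r-\omega^2U_\tau\xi_\tau)^2}{S^3}
=a^{rr}(\xi_r-b\,\xi_\tau)(\xi_r+b^*\xi_\tau).$$
Here $b$ is the root near $1$, a smooth function of $(U_\tau,U_r,\omega,\delta)$, and $f^*(\tau,r)=f(\tau,-r)$. The principal part of $L$ depends on the solution. We therefore take a null coordinate of the membrane as a further unknown.

Let $\mathcal Z$ be the space of smooth $z$ which are $\pi$-periodic in $\tau$, odd under $(\tau,r)\mapsto(-\tau,-r)$, and satisfy $z(\tau,R)=z(\tau,-R)$. Let $\mathcal Z'$ be the space of smooth $\pi$-periodic functions which are even under the same map. A smooth function $\Omega=\Omega(\delta)$ with $\Omega(0)=1$ will be fixed in Section 4. For $w=(U,\omega,z)\in\mathcal X:=\mathcal Y_0\times\mathbb{R}\times\mathcal Z$ put
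$$\zeta=\tau+\Omega r+z,\qquad F(w,\delta)=(E,\ \zeta_r-b\,\zeta_\tau)\in\mathcal Y\times\mathcal Z'.$$

Let $\tilde b=\zeta_r/\zeta_\tau$, and define $\tilde a$ and $\tilde L$ by replacing $b$ with $\tilde b$ in the factored form of $a$. The operator
\begin{equation}\label{Lam}
\Lambda(\dot U,\dot\omega,\dot z)=\Big(\tilde L\dot U+E_\omega\dot\omega,\ \
(\partial_r-\tilde b\,\partial_\tau)\dot z-\zeta_\tau(b_U\dot U+b_\omega\dot\omega)\Big)
\end{equation}
differs from $DF=D_wF$ only through $\tilde b-b$, which is the second component of $F$ divided by $\zeta_\tau$. Since $\tilde a^{r\tau}-a^{r\tau}$ is odd in $r$, for the $w$ considered below we have
\begin{equation}\label{appr}
|(DF-\Lambda)h|_0\leqslant C|F|_1|h|_2.
\end{equation}

Define $\Phi=(\theta,\rho)$ by $\theta+\Omega\rho=\zeta$ and $\theta-\Omega\rho=\zeta^*$. This map preserves the two boundary circles and commutes with the three symmetries defining $\mathcal Y$. It will always be a diffeomorphism of $\Sigma$; let $\mathcal J>0$ be its Jacobian. Both $d\zeta$ and $d\zeta^*$ are null for $\tilde a$, so in the coordinates $(\theta,\rho)$ the form $\tilde a$ is a multiple of $\xi_\rho^2-\Omega^2\xi_\theta^2$. Put
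$$\chi^2=(r/\rho)^{n-1}\mathcal J^{-1}\tilde a(d\rho,d\rho),\qquad Ph=(\chi h)\circ\Phi^{-1},\qquad
V=-\frac{\Box_\Omega(\chi\circ\Phi^{-1})}{\chi\circ\Phi^{-1}},$$
where $\Box_\Omega=\Delta-\Omega^2\partial_\tau^2$. Changing variables in the divergence and then removing the first order terms, we get
\begin{equation}\label{conj}
\begin{aligned}
\tilde Lh&=\mathcal J(\rho/r)^{n-1}\chi\cdot\big[(\Box_\Omega+V)Ph\big]\circ\Phi,\\
\langle\tilde Lh,h'\rangle&=\langle(\Box_\Omega+V)Ph,Ph'\rangle.
\end{aligned}
\end{equation}
The potential $V$ is smooth, even in both variables and $\pi$-periodic, and it is a smooth tame function of $(w,\delta)$. So the linearized operator has become the flat wave operator plus a potential. By solving $F=0$ we shall obtain the following theorem.

\begin{Theorem}\label{main} {\bf (Existence of periodic vibrations)}
For every $n\geqslant2$ there is an integer $m_0$, equal to $1$ if $n=2$ or if $n\geqslant5$ is odd, with the following property. For each $m\geqslant m_0$ there is a set $\mathcal C_m\subset(0,j_m)$ with
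$$\lim_{\eta\to0^+}\eta^{-1}\big|\mathcal C_m\cap(j_m-\eta,j_m)\big|=1,$$
such that for every $\nu\in\mathcal C_m$ the equation (\ref{mem}) has a radial timelike solution $u\in C^\infty(\mathbb{R}\times\overline B)$ which vanishes on $\mathbb{R}\times\partial B$ and has minimal period $2\pi/\nu$. As $\nu\to j_m$ we have, in every $C^s$ norm,
$$u=j_m^{-1}\sqrt\delta\,\big(U^0(\nu t,j_m|x|)+O(\delta)\big),\qquad \nu^2=j_m^2(1-\sigma\delta),$$
where $\sigma=\sigma(n,m)>0$. If $n\neq3$, then $U^0=\cos\tau\,\phi(r)$. If $n=3$, then $U^0$ is a superposition of the waves $\cos l\tau\,\phi(lr)$, $l$ odd, with nonzero first term.
\end{Theorem}

\section{Nondegeneracy of the radial modes}

Let $L_0=\Box_1$, let $K$ be its kernel in $\mathcal Y_0$, and let $\Pi$ be the orthogonal projection onto the closure of $K$. An orthogonal basis is given by
$$h_l=\cos l\tau\,\phi(lr),\qquad l\in\mathcal R:=\{l\geqslant1\text{ odd}:\ \phi(lR)=0\}.$$
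Let $\Pi_1$ be the orthogonal projection of $L^2(\Sigma,d\tau\,dr)$ onto the closed span of the functions $e^{ik(\tau+r)}$ with $k$ even and $\sin kR=0$.

Put $Q(f,g)=f_rg_r-f_\tau g_\tau$. When $\omega^2=1-\sigma\delta$, we have $E=L_0U+\delta G(U)+O(\delta^2)$ and $b=1+\delta b^1+O(\delta^2)$, where, for $h\in\mathcal Y_0$,
\begin{equation}\label{G}
\langle G(U),h\rangle=\sigma\langle U_{\tau\tau},h\rangle+\tfrac12\langle Q(U,U),Q(U,h)\rangle,
\qquad b^1=\tfrac12\big((U_r-U_\tau)^2-\sigma\big).
\end{equation}
For $n\ne3$ we call a smooth function {\it elementary} if it is a trigonometric polynomial in $\tau$. For $n=3$ every smooth function is called elementary.

\begin{Definition}
Let $\sigma>0$, and let $U^0\in K$ be elementary with $\langle U^0,h_1\rangle\neq0$. Put $G'=DG(U^0)$. The pair $(U^0,\sigma)$ is a nondegenerate profile if

{\rm(i)} $\Pi G(U^0)=0$;

{\rm(ii)} $\Pi G'$ is injective on $K$ and maps the space of elementary members of $K$ onto itself;

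{\rm(iii)} $c:=\Pi_1b^1(U^0)$ is positive, and is constant when $n\neq3$.
\end{Definition}

To find such profiles we need two lemmas on $\phi$. With $\beta_k=\pi(k+\frac{n-3}{4})$, McMahon's expansion \cite[\S10.21]{N} gives
\begin{equation}\label{mcm}
\eta_k:=j_k-\beta_k=O(1/k).
\end{equation}

\begin{Lemma}\label{zeros}
Let $n\neq3$ and $\mu=(n-1)(n-3)/4$. If $R>6|\mu|/\pi$, then $\sin2R\neq0$, no two members of $\mathcal R$ differ by $2$, and every $l\in\mathcal R\setminus\{1\}$ satisfies $l>\pi R/(2|\mu|)$. If $n\geqslant5$ is odd, then $\sin2R\neq0$ and $\mathcal R=\{1\}$ for every $m$.
\end{Lemma}

\noindent{\bf Proof.} The function $v=r^{(n-1)/2}\phi$ solves $v''+(1-\mu r^{-2})v=0$. Its Pr\"ufer angle, defined by $\tan\vartheta=v/v'$, satisfies $\vartheta'=1-\mu r^{-2}\sin^2\vartheta$ and gains $\pi$ between consecutive zeros. Hence $\eta_k=-\mu\int_{j_k}^\infty r^{-2}\sin^2\vartheta\,dr$. So the $\eta_k$ have one sign, $|\eta_k|$ strictly decreases, and $0<|\eta_m|<|\mu|/R<\pi/6$.

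Since $2R-2\eta_m\in\frac\pi2\mathbb{Z}$, we get $\sin2R\neq0$. If $lR=j_k$ with $l\geqslant3$ odd, then $l\eta_m-\eta_k$ lies in $\frac\pi2\mathbb{Z}$ and has modulus in $(0,l|\eta_m|)$. This gives the bound on $l$. If $lR=j_k$ and $(l+2)R=j_{k'}$ with $l\geqslant1$, then $2\eta_m+\eta_k-\eta_{k'}$ lies in $\frac\pi2\mathbb{Z}$ and has modulus in $(0,3|\eta_m|)$, which is impossible.

For odd $n\geqslant5$, the formula for Hankel functions of half-integer order gives $e^{2ij_k}=\Theta(j_k)$ for all $k$, where $\Theta$ is a rational function over $\mathbb{Q}(i)$. It is not constant, because $0\neq\eta_k\to0$. If $\sin2R=0$, then $\Theta(R)^2=1$. If $1<l\in\mathcal R$, then $\Theta(lR)=\Theta(R)^l$. By comparing degrees, neither equation is an identity in $R$. So in either case $R$ and $e^{2iR}$ would both be algebraic, contrary to Lindemann's theorem.\fin

We next compare the nonlinear frequency shifts. Put
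$$e=\phi'^2+\phi^2,\qquad q=\phi'^2-\phi^2=\tfrac12\Delta(\phi^2),\qquad \bar e(r)=\frac1r\int_0^re,$$
$$W=r^{n-1}e+(n-1)r^{n-2}\phi\phi'.$$
Then $e'=-2(n-1)\phi'^2/r\leqslant0$ and $W'=-(n-1)r^{n-3}\phi\phi'$. At a zero $x$ of $\phi$, Lommel's integral reads $\int_0^x\phi^2r^{n-1}dr=xW(x)/2$. Define, for $3\leqslant l\in\mathcal R$,
$$\sigma_*=\frac{\|Q(h_1,h_1)\|^2}{2\|h_1\|^2},\quad
\sigma_l=\frac{\|Q(h_1,h_l)\|^2+\frac12\langle Q(h_1,h_1),Q(h_l,h_l)\rangle}{l^2\|h_l\|^2},\quad
\sigma_\infty=\frac{\bar e(R)}2.$$

\begin{Lemma}
For every $n\geqslant2$, $m\geqslant1$ and $3\leqslant l\in\mathcal R$,
\begin{equation}\label{id1}
2RW(R)(\sigma_\infty-\sigma_*)=-(n-1)\int_0^R(\bar e-\phi^2)\phi\phi'\,r^{n-2}dr,
\end{equation}
\begin{equation}\label{id2}
4RW(lR)(\sigma_l-\sigma_\infty)=l^{n-3}\int_0^R\Delta g\;\phi(lr)^2\,r^{n-1}dr,\qquad g:=(n-1)\bar e+2q.
\end{equation}
\end{Lemma}

\noindent{\bf Proof.} All integrals are over $(0,R)$. Averaging in $\tau$ gives
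$$2RW(R)\sigma_*=\int\big[e^2+\tfrac12(\phi^4-3\phi^2\phi'^2)+\tfrac12(\phi'^4-3\phi^2\phi'^2)\big]r^{n-1}dr.$$
The derivatives of $r^{n-1}\phi^3\phi'$ and $r^{n-1}\phi\phi'^3$ have integral zero. Hence the second term contributes $0$ and the third contributes $(n-1)\int\phi\phi'^3r^{n-2}dr$. Therefore
$$2RW(R)\sigma_*=\int eW\,dr-(n-1)\int\phi^3\phi'r^{n-2}dr.$$
Since $e=(r\bar e)'$, we have $\int eW\,dr=2RW(R)\sigma_\infty-\int r\bar e\,W'dr$, and (\ref{id1}) follows.

With $\psi(r)=\phi(lr)$, averaging in $\tau$ also gives
$$2RW(lR)\sigma_l=\int e(r)\,(lr)^{n-1}e(lr)\,dr+l^{n-3}\int q\,\Delta(\psi^2)\,r^{n-1}dr.$$
In the first integral we write $(lr)^{n-1}e(lr)=W(lr)-(n-1)(lr)^{n-2}(\phi\phi')(lr)$ and integrate the term with $W(lr)$ by parts as before. Using $\bar e-e=-r\bar e'$, we find that the first integral equals
$$2RW(lR)\sigma_\infty-\frac{n-1}{2}\,l^{n-3}\int\bar e'\,(\psi^2)'\,r^{n-1}dr.$$
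As $\psi^2$ has a double zero at $R$, Green's formula yields (\ref{id2}).\fin

For $n\geqslant3$ we integrate (\ref{id1}) by parts and use $\bar e\geqslant e\geqslant\phi^2$. This gives
\begin{equation}\label{tw}
\begin{aligned}
2RW(R)(\sigma_\infty-\sigma_*)&=\frac{n-1}2\int_0^R\phi^2\Big(e+(n-3)\bar e-\frac{n-2}2\phi^2\Big)r^{n-3}dr\\
&\geqslant\frac{(n-1)(n-2)}4\int_0^{j_1}\phi^4r^{n-3}dr>0.
\end{aligned}
\end{equation}

\begin{Theorem}
A nondegenerate profile exists for every $m$ if $n=2$ or $n\geqslant5$ is odd, and for all large $m$ in the other dimensions. For $n\neq3$ one can take $(U^0,\sigma)=(h_1,\sigma_*)$.
\end{Theorem}

\noindent{\bf Proof.} Suppose first that $n\neq3$, and take $(h_1,\sigma_*)$. Lemma \ref{zeros} applies; for $n=2$ note that $R>2.4$. The function $G(h_1)$ contains only the harmonics $1$ and $3$, and $3\notin\mathcal R$. So (i) holds by the definition of $\sigma_*$. The operator $G'$ shifts harmonics by $0$ or $\pm2$, so $\Pi G'$ is diagonal on $K$. By (\ref{G}) its entries are $2\sigma_*$ for $l=1$ and $l^2(\sigma_l-\sigma_*)$ for $l>1$. Since $\sin2R\neq0$, the function $c$ is the mean of $b^1$, namely $(\sigma_\infty-\sigma_*)/2$. It is therefore enough to prove
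\begin{equation}\label{goal}
\sigma_\infty>\sigma_*,\qquad \sigma_l>\sigma_*\quad(1<l\in\mathcal R).
\end{equation}
This is done in Cases I and II. The resonant dimension is Case III.

{\bf Case I}\quad $n=2$. Here $\phi=J_0$. We use the classical bounds $rJ_0^2\leqslant2/\pi$ \cite[Theorem 7.31.2]{Sz} and $|J_1|\leqslant\min(r/2,0.6)$. The second one gives
$$0\leqslant-\bar e'=2r^{-2}\int_0^r\phi'^2\leqslant\min(r/6,\ 0.72/r).$$
Integrating (\ref{id1}) by parts,
$$2RW(R)(\sigma_\infty-\sigma_*)=\frac14+\frac12\int_0^R\phi^2\bar e'\,dr\geqslant\frac14-\frac{2\sqrt{0.12}}{\pi}>0.029.$$
The function $W+\phi^2/(2r)$ has derivative $-\phi^2/(2r^2)$ and tends to $2/\pi$. Hence
$$\frac2\pi\leqslant W(j_k)\leqslant\frac2\pi\Big(1+\frac1{4j_k^2}\Big)<\frac23,$$
and so $R(\sigma_\infty-\sigma_*)>0.021$.

Next, $\phi^2$ is the expectation of $e^{i\xi\cdot x}$, where $\xi$ is the sum of two independent uniformly distributed unit vectors in the plane. We have $|\xi|\leqslant2$, and $|\xi|^2$, $|\xi|^4$ have means $2$, $6$. The functions $q$ and $e$ are obtained by inserting the factors $-|\xi|^2/2$ and $2-|\xi|^2/2$. Thus $|\Delta q|\leqslant3$ and $|\Delta e|\leqslant1$. Since $\bar e(r)=\int_0^1e(sr)\,ds$, it follows that $|\Delta g|\leqslant7$. By Lemma \ref{zeros} we have $l>2\pi R$, so (\ref{id2}) gives
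$$R|\sigma_l-\sigma_\infty|\leqslant\frac{7R}{4l^2}\leqslant\frac7{16\pi^2R}<0.019.$$
This proves (\ref{goal}).

{\bf Case II}\quad $n\geqslant4$. The numbers $W(j_k)$ tend to a positive limit. So by (\ref{tw}), $R(\sigma_\infty-\sigma_*)$ has a positive lower bound independent of $m$. For odd $n$ nothing more is needed. In general, $r^{n-1}\phi^2$ is bounded and $\Delta g=O(r^{-3})$ at infinity. Hence (\ref{id2}) gives $R|\sigma_l-\sigma_\infty|\leqslant Cl^{-2}$, with $C$ independent of $m$. Since $l>\pi R/(2|\mu|)$, we obtain (\ref{goal}) for large $m$.

{\bf Case III}\quad $n=3$. Now $\phi=\sin r/r$, $R=m\pi$, $W(j_k)=1$, and $\mathcal R$ contains all odd $l\geqslant1$. We perturb from $R=\infty$.

For odd $l\in\mathbb{Z}$ let $f_l=e^{il\tau}\phi(lr)$, and write $U^0=\sum x_lf_l$ with $x_{-l}=x_l$ real. Condition (i) reads $\mathcal N_R(x)=\sigma Rx$, where
$$\mathcal N_R(x)_l=\sum_{l_1+l_2+l_3=l}p_R\,x_{l_1}x_{l_2}x_{l_3},\qquad
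p_R=\int_0^RQ(f_{l_1},f_{l_2})\,Q(f_{l_3},f_{-l})\,r^2dr.$$
The first derivatives of $f_l$ are bounded by $C\min(|l|,1/r)$. Therefore
\begin{equation}\label{pR}
|p_R|\leqslant C|l_il_j|\quad\text{for all }i\neq j,\qquad |p_R-p_\infty|\leqslant C/R.
\end{equation}
So the $\mathcal N_R$ are bounded cubic maps for the norm $\sum|l|e^{|l|}|x_l|$, and they converge in norm to $\mathcal N_\infty$.

As a function on $\mathbb{R}^3$, $Q(f_k,f_{k'})$ belongs to $L^2$, and its Fourier transform is supported in the shell $\big||k|-|k'|\big|\leqslant|\xi|\leqslant|k|+|k'|$. If three of the numbers $l_1,l_2,l_3,-l$ have the same sign, the two shells meet only in a sphere, and so $p_\infty=0$. Let $x^0$ represent $h_1$. It follows that $\mathcal N_\infty(x^0)=\lambda x^0$ with $\lambda=\lim R\sigma_*>0$. It also follows that $D\mathcal N_\infty(x^0)-\lambda$ is diagonal on even sequences, with entries $2\lambda$ and $\lim R(\sigma_l-\sigma_*)$, $l\geqslant3$.

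The function $\Delta g$ is even, integrable on $\mathbb{R}$ and entire of exponential type at most $2$. By the Paley--Wiener theorem it is orthogonal to $\cos2lr$ for $l\geqslant3$. Hence (\ref{id2}) gives $\lim8l^2R(\sigma_l-\sigma_\infty)=\int_0^\infty\Delta g\,dr$. We have $\Delta\bar e=e'/r$, $q'=e'-4\phi\phi'$ and $e'=-4\phi'^2/r$. The equation for $\phi$ gives $\int_0^\infty\phi\phi'/r=-\frac52\int_0^\infty\phi'^2/r^2$. Consequently
$$\int_0^\infty\Delta g\,dr=\int_0^\infty\frac{2e'+4q'}r\,dr=16\int_0^\infty\frac{\phi'^2}{r^2}\,dr>0.$$
Together with (\ref{tw}), this bounds the diagonal entries below by a positive constant. By the inverse function theorem, for large $R$ there is $x^R\to x^0$ with $\mathcal N_R(x^R)=\lambda x^R$. This gives (i) with $\sigma=\lambda/R$.

By (\ref{pR}), the matrix of $D\mathcal N_R(x^R)-D\mathcal N_\infty(x^0)$ has entries $o(1)e^{-|l-l'|}$. A Neumann series shows that $D\mathcal N_R(x^R)-\lambda$ has an inverse with entries $O(e^{-|l-l'|/2})$. It is thus bijective on rapidly decreasing even sequences, which is (ii).

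Finally, $\Pi_1$ averages along the lines $\tau+r=s$, so
$$4Rc(s)=\int_{-R}^R(U^0_r-U^0_\tau)^2(s-r,r)\,dr-2\lambda
\ \longrightarrow\ \int_{\mathbb{R}}\big(\partial_r[\cos(s-r)\phi(r)]\big)^2dr-2\lambda$$
uniformly in $s$. The Fourier transform of $e^{-ir}\phi$ is supported in $[-2,0]$, whence $\int_{\mathbb{R}}((e^{-ir}\phi)')^2dr=0$. So the limit does not depend on $s$, and it equals $2\lim R(\sigma_\infty-\sigma_*)>0$. This gives (iii).\fin

\section{Approximate solutions}

From now on $m$ and a nondegenerate profile are fixed, and constants may depend on them.

\begin{Lemma}
There are smooth functions $\Omega(\delta)$ and $w_0(\delta)=(U_0,\omega_0,z_0)\in\mathcal X$ such that $F(w_0(\delta),\delta)$ vanishes to infinite order at $\delta=0$ in every $C^s$ norm. Moreover,
$$U_0(0)=U^0,\qquad \omega_0=\sqrt{1-\sigma\delta},\qquad \Omega=1+\kappa\delta+O(\delta^2),\qquad\kappa>0.$$
At $\delta=0$ we have $\zeta=Z(\tau+r)$, where $Z'>0$, and $Z$ is the identity if $n\neq3$.
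\end{Lemma}

\noindent{\bf Proof.} By Borel's lemma it suffices to find formal series $\sum\delta^pU^p$, $\sum\delta^pz^p$ and $\sum\delta^p\Omega^p$. All their coefficients will be elementary.

For elementary $f\in\mathcal Y$ with $\Pi f=0$, the equation $L_0U=f$ has an elementary solution in $\mathcal Y_0$. This is the Fredholm alternative in each harmonic. For $n=3$ we also use that the nonzero eigenvalues $l^2-k^2/m^2$ have modulus at least $m^{-2}$. The equation of order $\delta$ is $L_0U^1=-G(U^0)$, which is solvable by (i). For $p\geqslant1$, the equation of order $\delta^{p+1}$ is
$$L_0U^{p+1}+G'U^p=f^p(U^0,\dots,U^{p-1}).$$
By (ii), it becomes solvable after we add an elementary member of $K$ to $U^p$.

Now expand $b=1+\sum\delta^pb^p$. The second component of $F$ gives $z^0_r=z^0_\tau$ and
\begin{equation}\label{zp}
(\partial_r-\partial_\tau)z^p=b^p-\Omega^p+\sum_{i=1}^pb^iz_\tau^{p-i}\qquad(p\geqslant1).
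\end{equation}
Integrating each harmonic in $r$, we see that this is solvable in $\mathcal Z$ exactly when $\Pi_1$ annihilates the right side. Note that $\Pi_1$ commutes with multiplication by smooth functions in its range. For $p=1$ the condition is $cZ'=\Omega^1$. We therefore put $Z'=\kappa/c$ and $Z(0)=0$, where $\kappa=\Omega^1>0$ is chosen so that $Z'$ has mean $1$.

For $p\geqslant2$ we add to $z^{p-1}$ an odd function $Y(\tau+r)$ in the range of $\Pi_1$. This changes the projection of the right side of (\ref{zp}) by $cY'$. So the condition determines $Y'$, and $\Omega^p$ is determined by requiring that $Y'$ have mean zero.\fin

In particular $\Phi$ is a diffeomorphism for $(w,\delta)$ near $(w_0(0),0)$.

\begin{Lemma}\label{H}
We have $V(w_0(\delta),\delta)=\delta V^1+O(\delta^2)$ in every $C^s$ norm. Put $\mathcal H=-2\kappa\partial_\tau^2+V^1$. There is $c_0\in(0,1)$ such that, for all large $k$, the compression of $\mathcal H$ to the span of $\{h_l:l\in\mathcal R,\ l\leqslant k\}$ has no eigenvalue in $(-4c_0,4c_0)$.
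\end{Lemma}

\noindent{\bf Proof.} At $\delta=0$ we have $\tilde a(d\rho,d\rho)=\mathcal J$, so $\chi=(r/\rho)^{(n-1)/2}$. This equals $1$ if $n\neq3$. If $n=3$, it solves the radial wave equation in $(\theta,\rho)$, because $r$ solves the one-dimensional wave equation in these coordinates. In both cases $V=0$ at $\delta=0$.

By (\ref{conj}), the value $P_0$ of $P$ at $\delta=0$ maps $K$ onto $K$. Along $w_0$ we have $\tilde L=L_0+\delta G'+O(\delta^2)$. Differentiate the second identity of (\ref{conj}) at $\delta=0$, with $h,h'\in K$. The terms containing $\partial_\delta P$ vanish because $L_0$ is symmetric on $\mathcal Y_0$. We get
$$\langle G'h,h'\rangle=\langle\mathcal HP_0h,P_0h'\rangle.$$
Hence $\Pi\mathcal H$ is injective on $K$, by (ii).

If no $c_0$ existed, there would be unit eigenvectors of compressions with $k\to\infty$ and eigenvalues tending to $0$. Their second $\tau$-derivatives are bounded in $L^2$. Since each harmonic contributes at most one dimension, a subsequence converges in $L^2$. The limit is a unit vector $x=\Pi x$ with $2\kappa x_{\tau\tau}=\Pi V^1x$. This equation shows that all $\tau$-derivatives of $x$ are in $L^2$. So $x\in K$, a contradiction.\fin

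\section{The linearized equations}

Let $\delta\in I=[\eps/2,\eps]$, and assume that
\begin{equation}\label{nb}
|w-w_0(\delta)|_{d+2}\leqslant\eps^{10},
\end{equation}
where $d$ is a large integer depending only on $n$. Then $|V-\delta V^1|_4\leqslant C\eps^2$. We first choose a large odd integer $l_0$, and then take $\eps$ small.

We split $\mathcal Y$ into blocks indexed by $l=l_0,l_0+2,\dots$. The block $l_0$ consists of all harmonics up to $l_0$, and a block $l>l_0$ consists of the single harmonic $\cos l\tau$. Let $D_l$ be the compression of $\Box_\Omega+V$ to the block $l$, with the Dirichlet condition. It is self-adjoint. Let $\alpha_l=\alpha_l(w,\delta)$ be the distance from $0$ to its spectrum.

On the block $l_0$, zero is an isolated eigenvalue of $L_0$ of finite multiplicity, and $D_{l_0}=L_0+\delta\mathcal H+O(\eps^2)$. First order perturbation theory and Lemma \ref{H} give
\begin{equation}\label{low}
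\alpha_{l_0}\geqslant c_0\eps,
\end{equation}
with $c_0$ independent of $l_0$. The remaining divisors are controlled by the conditions
\begin{equation}\label{Dio}
|\sin(pR\Omega)|\geqslant\eps^2p^{-2}\qquad(p=1,2,\dots),
\end{equation}
\begin{equation}\label{Mel}
\alpha_l\geqslant\gamma_l:=\min(\eps l^{1/2},\,l^{-1/10})\qquad(l>l_0).
\end{equation}

\begin{Lemma}\label{pair}
Assume (\ref{nb}), (\ref{Dio}) and (\ref{Mel}). If $l_0\leqslant l<l'$ and $p=l'-l$, then
$$\alpha_l\alpha_{l'}\geqslant c_0\,l_0^{1/2}\eps^2p^{-2}.$$
\end{Lemma}

\noindent{\bf Proof.} {\bf Case I}\quad $l'\leqslant\eps^{-3}p^2$. Then $l^{-1/10}\geqslant l'^{-1/10}\geqslant\eps l_0^{1/2}/p$. So (\ref{low}) and (\ref{Mel}) give $\alpha_l\geqslant c_0\eps/p$ and $\alpha_{l'}\geqslant\eps l_0^{1/2}/p$.

{\bf Case II}\quad $x:=l'\eps^3p^{-2}>1$. Then $l\geqslant l'/2>l_0$, and both $\alpha_l$ and $\alpha_{l'}$ are at least $l'^{-1/10}$. By (\ref{mcm}), the eigenvalues of $D_l$ are $\Omega^2l^2-\beta_k^2/R^2+O(1)$. Hence $|R\Omega l-\beta_k|\leqslant C(1+\alpha_l)/l$ for some $k$, and similarly for $l'$. Subtracting and using (\ref{Dio}), we get
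$$\eps^2p^{-2}\leqslant C\big(1+\max(\alpha_l,\alpha_{l'})\big)/l'.$$
For small $\eps$ this implies $\max(\alpha_l,\alpha_{l'})\geqslant x\geqslant x^{1/10}$. Therefore $\alpha_l\alpha_{l'}\geqslant\eps^{3/10}p^{-1/5}$, which is more than we need.\fin

\begin{Lemma}\label{wave}
Under the same assumptions, $\tilde L:\mathcal Y_0\to\mathcal Y$ is bijective. For some $d_1=d_1(n)$ and all $s\geqslant0$,
$$|\tilde L^{-1}f|_s\leqslant C_s\eps^{-2}\big(|f|_{s+d_1}+|w|_{s+d_1}|f|_{d_1}\big).$$
\end{Lemma}

\noindent{\bf Proof.} By (\ref{conj}) it suffices to treat $(\Box_\Omega+V)v=f$. Denote the block components by $v_l,f_l$, and the off-diagonal blocks of $V$ by $V_{ll'}$. Only Fourier coefficients of $V$ of order at least $p=|l-l'|$ contribute to $V_{ll'}$. Thus $\|V_{ll'}\|\leqslant C_sp^{-s}|V|_{s+1}$ for $s\geqslant1$, with $C_s$ independent of $l_0$.

With $x_l=\alpha_l^{1/2}v_l$ and $y_l=\alpha_l^{1/2}D_l^{-1}f_l$, the equation is $x+Mx=y$, where $M_{ll}=0$ and $M_{ll'}=\alpha_l^{1/2}D_l^{-1}V_{ll'}\alpha_{l'}^{-1/2}$. By Lemma \ref{pair},
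$$\|M_{ll'}\|\leqslant Cl_0^{-1/4}p^{-2},\qquad \|M_{ll'}\|\leqslant C_s\eps^{-1}|V|_{s+4}\,p^{-s-2}.$$
We take $l_0$ so large that $\sum_{l'}\|M_{ll'}\|\leqslant1/4$. Put $[x]_s=\sup_ll^s\|x_l\|$. Since $l^s\leqslant2l'^s+C_sp^s$, we have
$$[Mx]_0\leqslant\tfrac14[x]_0,\qquad [Mx]_s\leqslant\tfrac12[x]_s+C_s\eps^{-1}|V|_{s+4}[x]_0.$$
So the Neumann series converges in all these norms, and a smooth solution is unique. As $\alpha_l^{-1/2}\leqslant C\eps^{-1/2}l$, we obtain
$$[v]_s\leqslant C_s\eps^{-2}\big(|f|_{s+2}+|V|_{s+5}|f|_1\big).$$

This controls all $\tau$-derivatives of $v$ in $L^2$. We now apply the elliptic estimates for the Dirichlet problem to $\Delta v=\Omega^2v_{\tau\tau}+f-Vv$. By induction on the number of space derivatives, $v$ is smooth and
$$\|v\|_{H^s}\leqslant C_s\big(\|\partial_\tau^sv\|+\|v\|+\|f-Vv\|_{H^{s-2}}\big),$$
where the Sobolev norms are taken on the product of the circle and the ball. Moreover $\|Vv\|_{H^{s-2}}\leqslant C_s(\|v\|_{H^{s-2}}+|V|_{s-2}\|v\|)$, and the first term is absorbed by interpolation. Sobolev's embedding gives the stated bound.\fin

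\begin{Theorem}\label{inv}
Assume (\ref{nb}), (\ref{Dio}) and (\ref{Mel}). Then $\Lambda:\mathcal X\to\mathcal Y\times\mathcal Z'$ is bijective, and for all $s\geqslant0$,
$$|\Lambda^{-1}f|_s\leqslant C_s\eps^{-6}\big(|f|_{s+d}+|w|_{s+d}|f|_d\big).$$
\end{Theorem}

\noindent{\bf Proof.} Consider first the equation $(\partial_r-\tilde b\partial_\tau)\dot z=f$ with $f\in\mathcal Z'$. In the coordinates $(\zeta,r)$ the operator is $\partial_r$. So $\dot z=Y(\zeta)+\int_0^rf(\zeta,r')\,dr'$, with $Y$ odd and $\pi$-periodic. The boundary condition in $\mathcal Z$ becomes
$$Y(\theta+\Omega R)-Y(\theta-\Omega R)=-\int_0^Rf(\theta+\Omega R,r)\,dr-\int_{-R}^0f(\theta-\Omega R,r)\,dr.$$
The right side is even and $\pi$-periodic. By Fourier series and (\ref{Dio}), a solution exists if and only if
$$\mathcal Mf:=\frac1{4\pi R}\int_\Sigma f\,\zeta_\tau\,d\tau\,dr=0.$$
It is then unique and satisfies a tame estimate with constant $C_s\eps^{-2}$.

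Now let the right side of (\ref{Lam}) be $(f_1,f_2)$. The first equation gives $\dot U=\tilde L^{-1}(f_1-E_\omega\dot\omega)$. The second is solvable exactly when
\begin{equation}\label{solv}
T\dot\omega+\mathcal M\big(f_2+\zeta_\tau b_U\tilde L^{-1}f_1\big)=0,\qquad
T:=\mathcal M\big(\zeta_\tau(b_\omega-b_U\tilde L^{-1}E_\omega)\big).
\end{equation}

It remains to bound $|T|$ from below. Both $\sqrt\delta E$ and $b$ depend on $(U,\delta)$ only through $\sqrt\delta U$. Hence $\partial_\delta E=(LU-E)/(2\delta)$ and $\partial_\delta b=b_UU/(2\delta)$. Put $v=w_0'(\delta)+(U_0/(2\delta),0,0)$. Differentiating $F(w_0(\delta),\delta)$, we see that $DF(w_0,\delta)v=(0,-\Omega')$ up to an error of infinite order in $\eps$. By (\ref{nb}), with $d$ large compared with $d_1$,
$$\Lambda v=(0,-\Omega')+O(\eps^9)\quad\text{in }C^{d_1+1}.$$
Applying (\ref{solv}) to $v$ and using Lemma \ref{wave}, we get $T\omega_0'=\Omega'+O(\eps^7)$. So $T=-2\kappa/\sigma+O(\eps)$. We can now solve successively for $\dot\omega$, $\dot U$ and $\dot z$, losing a factor $\eps^{-2}$ each time.\fin

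\section{Periodic solutions}

We first estimate the set of $\delta$ that has to be excluded.

\begin{Lemma}\label{meas}
Let $I'\subset I$ be an interval on which (\ref{nb}) holds and on which $w$ is either constant or equal to $w_0(\delta)$. Then for $l>l_0$,
\begin{equation}\label{bad}
\big|\{\delta\in I':\alpha_l<2\gamma_l\}\big|\leqslant C(1+l|I'|)\,\gamma_l\,l^{-2}.
\end{equation}
Moreover, let $I_0$ be the set of $\delta\in I$ which satisfy (\ref{Dio}) and $\alpha_l(w_0(\delta),\delta)\geqslant2\gamma_l$ for all $l>l_0$. Then $|I\setminus I_0|=o(\eps)$.
\end{Lemma}

\noindent{\bf Proof.} On $I'$ we have $|\partial_\delta V|_0\leqslant C$. By the min-max principle, each eigenvalue of $D_l$ increases with $\delta$ at a rate at least $\kappa l^2$, provided $l_0$ is large. By (\ref{mcm}), at most $C(1+l|I'|)$ eigenvalues enter $[-2,2]$. This proves (\ref{bad}).

Since $\Omega'$ is close to $\kappa$, condition (\ref{Dio}) fails on a set of measure at most $C\eps^2\sum_p(1+p\eps)p^{-3}=O(\eps^2)$. By (\ref{bad}), the proportion of $I$ removed by the block $l$ is at most $C(l^{-3/2}+l^{-11/10})$, which is summable. For each fixed $l$ this proportion is zero when $\eps$ is small. Indeed, if $l\notin\mathcal R$, then $\alpha_l$ has a positive limit. If $l\in\mathcal R$, then
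$$\alpha_l\geqslant\delta(2\kappa l^2-|V^1|_0)-C_l\delta^2\geqslant2\eps l^{1/2},$$
again because $l_0$ is large. The last assertion follows by dominated convergence.\fin

\noindent{\bf Proof of Theorem \ref{main}.} There are smoothing operators $\mathcal S_N$ on $\mathcal X$ with
$$|\mathcal S_Nh|_{s+j}\leqslant C_{s,j}N^j|h|_s,\qquad |h-\mathcal S_Nh|_s\leqslant C_{s,j}N^{-j}|h|_{s+j}.$$
To obtain them, apply the usual smoothing operators on $\Sigma$ and symmetrize. Then subtract $U(\tau,R)$ from $U$, and $\frac r{2R}(z(\tau,R)-z(\tau,-R))$ from $z$. These projections are bounded on every $C^s$.

{\bf Step 1}\quad The iteration. Put $A=8d+40$ and $N_k=\eps^{-10(3/2)^k}$. By repeated bisection, let $\mathcal P_k$ be the partition of $I$ into equal intervals with length in $(\frac12N_k^{-2A},N_k^{-2A}]$. We construct Borel sets $I_0\supset I_1\supset\cdots$ and functions $w_k(\delta)$ which, on $I_k$, satisfy (\ref{nb}) and
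\begin{equation}\label{ind}
|F(w_k,\delta)|_0\leqslant N_k^{-A},\qquad \alpha_l(w_k,\delta)\geqslant(1+2^{-k})\gamma_l\quad(l>l_0).
\end{equation}
This holds for $k=0$. Suppose that it holds up to $k$. In each $I'\in\mathcal P_k$ which meets $I_k$, choose $\delta'\in I'\cap I_k$. Define $w_{k+1}$ on $I'$ to be the constant
$$w_{k+1}=w_k(\delta')+\mathcal S_{N_k}h,\qquad h=-\Lambda^{-1}F\ \text{ evaluated at }(w_k(\delta'),\delta').$$
Let $I_{k+1}$ be the subset of $I_k$ where $w_{k+1}$ satisfies the second condition of (\ref{ind}) at level $k+1$. The constants below do not depend on $k$ or $\eps$.

Let $B_{k,s}=1+\sup|w_k|_s$. For $s\geqslant d+2$ and $j\leqslant k$, Theorem \ref{inv} gives $B_{j+1,s}\leqslant C_sN_j^{d+3}B_{j,s}$. Since $\prod_{j<k}N_j\leqslant N_k^2$, it follows that
$$B_{k,s}\leqslant C_s^{k+1}N_k^{2d+6}\leqslant C_s'N_k^{2d+9-2}\qquad\text{for every }s.$$
The exponent $2d+7$ does not depend on $s$. Interpolating between (\ref{ind}) and a sufficiently high norm, we get $|F(w_k,\delta')|_s\leqslant C_sN_k^{1-A}$ for every $s$. Theorem \ref{inv} now gives
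$$|h|_s\leqslant C_sN_k^{2d+9-A}=C_sN_k^{-3A/4-1}.$$
If $k\geqslant1$, then $w_k$ is constant on $I'$, while $w_0$ varies there by $O(N_0^{-2A})$ if $k=0$. Thus, on $I'$,
\begin{equation}\label{inc}
|w_{k+1}-w_k|_s\leqslant C_sN_k^{-3A/4}\qquad\text{for every }s.
\end{equation}
Summing these bounds shows that $w_{k+1}$ satisfies (\ref{nb}) on $I'$. By Taylor's formula and (\ref{appr}), for $\delta\in I'$,
$$|F(w_{k+1},\delta)|_0\leqslant C\big(|F|_1|h|_2+N_k^{-A}|h|_{A+2}+|h|_2^2+|I'|\big)\leqslant CN_k^{-3A/2-2}\leqslant N_{k+1}^{-A}.$$
This closes the induction.

{\bf Step 2}\quad The excluded set. Let $\delta\in I_k\setminus I_{k+1}$, and let $l$ be a block for which the new condition fails. By (\ref{inc}), $\alpha_l$ has changed by at most $CN_k^{-3A/4}$. Hence
$$2^{-k-1}\eps\,l^{-1/10}\leqslant2^{-k-1}\gamma_l\leqslant CN_k^{-3A/4},$$
which forces $l\geqslant N_k^{5A}$. For such $l$ we have $l|I'|\geqslant1$ for all $I'\in\mathcal P_k$. Summing (\ref{bad}) over $l$ and $I'$, we get
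$$|I_k\setminus I_{k+1}|\leqslant C\eps\sum_{l\geqslant N_k^{5A}}l^{-11/10}\leqslant C\eps N_k^{-A/2}.$$
By Lemma \ref{meas}, the set $I_\infty=\bigcap I_k$ satisfies $|I\setminus I_\infty|=o(\eps)$. For $\delta\in I_\infty$, the sequence $w_k$ converges in $C^\infty$ to a solution $w(\delta)$ of $F=0$. It satisfies (\ref{nb}), (\ref{Dio}), (\ref{Mel}) and $|w-w_0|_s\leqslant C_s\eps^{10}$ for all $s$.

{\bf Step 3}\quad The frequencies. Let $v_1,v_2$ be the values of $w-w_0$ at $\delta_1,\delta_2\in I_\infty$. For fixed $v_2$, the $\delta$-derivative of $F(w_0(\delta)+v_2,\delta)$ is $O(\eps^{10})$ in $C^d$. At an exact solution $DF=\Lambda$. So Taylor's formula and Theorem \ref{inv} give
$$|v_2-v_1|_0\leqslant C\eps^{-6}\big(|v_2-v_1|_{d+2}^2+\eps^{10}|\delta_2-\delta_1|\big).$$
By interpolation, $|v_2-v_1|_{d+2}^2\leqslant C\eps^{10}|v_2-v_1|_0$. Hence $\omega-\omega_0$ has Lipschitz constant $O(\eps^4)$ on $I_\infty$, and its size is $O(\eps^{10})$. Since $\omega_0'(0)=-\sigma/2\neq0$, the set $\omega(I_\infty)$ fills a proportion $1-o(1)$ of the interval $\omega_0(I)$.

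Let $\mathcal C_m$ be the union of the sets $R\,\omega(I_\infty)$ over all small $\eps=2^{-i}$. It has density one on the left of $j_m$. For $\nu\in\mathcal C_m$, formula (\ref{ansatz}) gives a smooth solution of (\ref{mem}) with the stated boundary values and expansion. It is timelike because its gradient is small. Its first harmonic is not zero, so its minimal period is $2\pi/\nu$.\fin

\section{Comparison with the hyperbolic mean curvature flow}

A nonrelativistic law for a vibrating membrane, suggested by Yau \cite{Y}, is
\begin{equation}\label{hmcf}
X_{tt}=H\vec n,
\end{equation}
where $H\vec n$ is the mean curvature vector of the immersion $X(\cdot,t)$. He, Kong and Liu \cite{HKL} studied it under the name hyperbolic mean curvature flow. For transverse vibrations of a flat drum, (\ref{mem}) and (\ref{hmcf}) have the same linearization. Nevertheless, the question of periodic motions has opposite answers for the two equations.

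\begin{Theorem}
Let $X$ be a smooth time-periodic solution of (\ref{hmcf}) on a connected manifold. If one point stays at rest, in particular if the boundary is nonempty and clamped, then $X$ is independent of $t$.
\end{Theorem}

\noindent{\bf Proof.} Since $X_{tt}$ is normal, in local coordinates we have
$$\frac{\partial}{\partial t}\big(X_t\cdot X_{x^i}\big)=\frac12\frac{\partial}{\partial x^i}|X_t|^2.$$
Integrating over one period, we see that $\int|X_t|^2dt$ is constant on the manifold. It vanishes at the point which is at rest, so $X_t\equiv0$.\fin

\end{document}
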